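\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbf{R}}
\def\S{\mathbf{S}}
\def\B{\mathbf{B}}
\def\T{\mathbf{T}}
\def\Z{\mathbf{Z}}
\def\II{{\rm II}}
\def\tr{\operatorname{tr}}
\def\vol{\operatorname{vol}}
\def\Div{\operatorname{div}}
\def\Ric{{\rm Ric}}
\def\eps{\epsilon}

\title{Rigidity of small spherical caps via minimal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Min-Oo's conjecture, which is false for the hemisphere, is true for all sufficiently small spherical caps in every dimension $n\ge3$. The competing manifold need not be close to the cap, and no assumption is made on its interior metric size, its topology or its spin structure. The proof uses the stability of minimal graphs.
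\end{abstract}

\maketitle

\section{Introduction}

One way to test our understanding of scalar curvature is to take a domain in a model space, keep its boundary geometry fixed, and ask whether the scalar curvature inside can be raised. For Euclidean and hyperbolic balls, positive mass theorems show that it cannot (see \cite{Miao02,ST02,ACG08}). The corresponding statement for the sphere was expected to be the following (see \cite{MinOo98}).

\begin{conj}[Min-Oo]\label{minoo}
A metric on the hemisphere $\S^n_+$ with scalar curvature at least $n(n-1)$, whose boundary is totally geodesic and isometric to the unit sphere, is the standard one.
\end{conj}

Brendle, Marques and Neves \cite{BMN11} disproved this for every $n\ge3$. Their counterexample can be made standard near the equator, so caps slightly smaller than a hemisphere are not rigid either. Smaller caps, however, are \emph{locally} rigid \cite{BM11}. We write $\B_\delta$ for a closed geodesic ball of radius $\delta$ in the unit sphere $\S^n$.

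\begin{theorem}[Brendle--Marques]\label{BMthm}
Suppose that $\cos\delta\ge2/\sqrt{n+3}$. Let $g$ be a metric on $\B_\delta$ that induces the standard metric on the boundary and satisfies%
\footnote{Mean curvatures of boundaries are taken with respect to the outward normal, so that the unit ball in $\R^n$ has $H=n-1$.}
$R_g\ge n(n-1)$ and $H_g\ge(n-1)\cot\delta$. If $g$ is sufficiently close to the standard metric in $C^2$, then it is isometric to the standard metric.
\end{theorem}

These two results leave a basic question open.

\begin{problem}\label{prob}
Is any spherical cap rigid without the closeness assumption?
\end{problem}

Cox, Miao and Tam \cite{CMT13} enlarged the range of $\delta$ in Theorem~\ref{BMthm}, and Qing and Yuan \cite{QY16} extended it to small balls in vacuum static spaces. Both results are local. The global results known to us all require an additional hypothesis in the interior. Examples are a fixed conformal class \cite{HW06}, a Ricci lower bound \cite{HW09}, an isoperimetric condition in dimension three \cite{Eich09}, or the pointwise inequality $g\ge\hat g$ with the standard metric. The last of these was treated for three-dimensional caps by Hu, Liu and Shi \cite{HLS22}; for recent comparison theorems of this kind in all dimensions, see \cite{WWXZ26}. To our knowledge, Problem~\ref{prob} has not been answered even for $n=3$.

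Our main result answers it in all dimensions (cf.\ Theorem~\ref{rigThm} below).

\begin{theorem}\label{mainThm}
For every $n\ge3$ there is a constant $\delta_n>0$ with the following property. Let $0<\delta\le\delta_n$, and let $(M^n,g)$ be a compact connected Riemannian manifold such that
\begin{enumerate}[\qquad\rm(1)]
\item $R_g\ge n(n-1)$ on $M$;
\item $\partial M$ is isometric to $\partial\B_\delta$;
\item $H_g\ge(n-1)\cot\delta$ on $\partial M$.
\end{enumerate}
Then $(M,g)$ is isometric to $\B_\delta$.
\end{theorem}

In particular, a closed manifold with $R\ge n(n-1)$ that agrees with $\S^n$ outside a small cap is $\S^n$ (cf.\ Theorem~\ref{closedThm}). By \cite{BMN11}, some restriction on the radius is necessary. We do not determine the best one.

Let us explain the method. For comparison, in \cite{HLS22} the second variation of a $\mu$-bubble is played against a topological inequality, which comes from a map of nonzero degree and the Gauss--Bonnet formula. The terms that one normally discards in this argument, such as the bending of the bubble, are kept. They must vanish in the rigid case, and they must be small when the data are slightly perturbed. In that paper the assumption $g\ge\hat g$ supplies the coordinates in which $g$ is compared with the model. We have no such coordinates, and our plan is to \emph{produce} them from the bending terms in a stability inequality.

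To this end we work one dimension higher. We graft $M$ conformally into a flat torus and obtain a closed manifold $X$. After a conformal change, $X$ is scalar-flat except for a bump of negative curvature, whose size $m\ge0$ plays the role of a mass. For each coordinate of the torus we find a minimal graph in $X\times\R$. These graphs are $\mu$-bubbles with $\mu=0$, and the topological input is the fact that $X$ carries no metric of positive scalar curvature. The stability inequality then bounds a weighted $L^2$-norm of their second fundamental forms in terms of $m$. Two difficulties remain:
\begin{enumerate}[\qquad(a)]
\item \emph{The height functions of the graphs need not be coordinates on $M$, whose geometry is arbitrary.}
\item \emph{Even where they are coordinates, the metric differs from the flat one by $O(\sqrt m)$, which is much larger than $m$.}
\end{enumerate}
Regarding (a), we show that the region where they fail can be cut off at a cost of $O(m)$ in Dirichlet energy (Proposition~\ref{chartProp}). Regarding (b), we use the static potential of the sphere to cancel all terms of first order (Lemma~\ref{mainTerm}). The remaining terms carry a factor of $\delta^2$. The outcome is an inequality $m\le C\delta^2m$, so $m=0$ for small $\delta$, and rigidity follows.

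Several ingredients come from earlier work. The scalar curvature identity for graphs goes back to Schoen and Yau \cite{SY81}, and we use it in a weighted form taken from \cite[Section 3.1]{OAI26b}. Compactification by a torus is due to Lohkamp \cite{Loh99}. In dimension three, a bound for Hessians by the mass was found for harmonic functions in \cite{BKKS22}, and Dong and Song \cite{DS25} used it to excise a bad region. The static potential is used as a weight in \cite{BM11}.

\section{Elements of the minimal graph technique}\label{Sec_el}

In this section we fix notation, define the mass, and record the stability inequality for minimal graphs.

\subsection{A torus containing the cap}\

Put $a=\frac{4(n-1)}{n-2}$ and $p=\frac{n+2}{n-2}$. Let $g_E$ be the Euclidean metric, with derivative $\partial$ and Laplacian $\Delta_E$, and let $r=|x|$. For $\eps=\tan^2(\delta/2)$ define
\[
U_0=(1+\eps r^2)^{-\frac{n-2}{2}},\qquad Z_0=(1-\eps r^2)(1+\eps r^2)^{-\frac n2},\qquad c=n(n-2)\eps .
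\]
These functions satisfy
\begin{equation}\label{modelEq}
-\Delta_EU_0=cU_0^p,\qquad -\Delta_EZ_0=pc\,U_0^{p-1}Z_0 .
\end{equation}
The metric $\hat g=U_0^{4/(n-2)}g_E$ is round and has scalar curvature $\lambda:=ac$. Up to scaling, $(\{r\le1\},\hat g)$ is $\B_\delta$. The quotient $Z_0/U_0$ is the static potential of the cap.

Let $\T=\R^n/(24\Z)^n$. For $1\le s\le10$ write $S_s=\{r=s\}$ and $Y_s=\T\setminus\{r<s\}$. Let $(M,g)$ be compact and connected, with $\partial M$ isometric to $(S_1,\hat g)$. Set
\[
X=M\cup_{S_1}Y_1,\qquad X_s=M\cup\{1\le r\le s\},
\]
where the gluing uses the normal coordinates of $g$ and $\hat g$. We fix a smooth function $\beta\ge0$ on $\T$, supported in $Y_{10}$, with $\int\beta\,dx=1$.

Throughout, $C$ and the constants in $O(\cdot)$ depend only on $n$, and $\eps$ is smaller than a constant depending only on $n$. None of these constants depends on $M$ or its metric.

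Our topological input is the generalized Geroch theorem.

\begin{theorem}\label{geroch}
A closed oriented $n$-manifold that admits a map of degree one to $\T$ carries no metric of positive scalar curvature.
\end{theorem}

This is proved in \cite{SY79} for $n\le7$ and in \cite{GL80} for spin manifolds. For the general case see \cite{SY22}, and also \cite{BZ26,OAI26a}. It applies to $X$, or to its orientation cover, since either one contains a copy of $Y_1$. As $a>4$, positivity of $-4\Delta+R$ implies positivity of the conformal Laplacian. Hence
\begin{equation}\label{lambda1}
\lambda_1(-4\Delta+R)\le0\quad\text{for every smooth metric on }X.
\end{equation}

\subsection{The mass}\

\begin{definition}
A metric $\gamma$ on $X_9$ is \emph{admissible} if $\gamma=\hat g$ for $r\ge2$, if $R_\gamma\ge\lambda/2$, and if $\gamma$ is either smooth or has a corner along $S_1$ with $H_-\ge H_+$. Here $H_-$ and $H_+$ are the mean curvatures of $S_1$ computed inside and outside $M$, for the normal pointing out of $M$.
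\end{definition}

An admissible metric determines a conformal class on $X$, which contains $\gamma$ over $X_9$ and $g_E$ over $Y_2$. The quadratic form of its conformal Laplacian is
\begin{align*}
Q_\gamma(w,y)={}&\int_{X_2}\big(a|dw|_\gamma^2+R_\gamma w^2\big)dV_\gamma+2\int_{S_1}(H_--H_+)w^2d\sigma_\gamma\\
&+a\int_{Y_2}|\partial y|^2dx+a\,\frac{U_0'(2)}{U_0(2)}\int_{S_2}y^2d\sigma .
\end{align*}
It is defined for $w\in H^1(X_2)$ and $y\in H^1(Y_2)$ with $y=U_0w$ on $S_2$. We define the \emph{mass} $m=m(\gamma)$ by
\[
-m=\inf\Big\{Q_\gamma(w,y):\ \int\beta y^2dx=1\Big\}.
\]
It depends only on the conformal class. The last coefficient in $Q_\gamma$ is $O(\eps)$, so $Q_\gamma+\int\beta y^2dx$ is coercive by the trace and Poincar\'e inequalities. Thus $-m$ is a simple eigenvalue, and there is a unique positive minimizer $(w,y)$. Let
\[
g_0=w^{\frac4{n-2}}\gamma\ \text{ on }X_2,\qquad g_0=y^{\frac4{n-2}}g_E\ \text{ on }Y_2,\qquad f=y-1.
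\]
If $\gamma$ is smooth, then so is $g_0$, and the Euler--Lagrange equation says that
\begin{equation}\label{R0}
a\Delta_Ey=m\beta y\ \text{ on }Y_2,\qquad R_{g_0}\,dV_{g_0}=-m\beta y^2dx\ \text{ on }X.
\end{equation}
In particular, $g_0$ is scalar-flat on $X_9$. From now on $\nabla$, $\Delta$, $dV$ and norms without a subscript refer to $g_0$.

\begin{lemma}\label{aprioriLemma}
If $\gamma$ is smooth and admissible, then $0\le m\le C\eps$, and $\|f\|_{C^k(Y_3)}\le C_k\sqrt\eps$ for each $k$.
\end{lemma}

\begin{proof}
If $m<0$, then $R_{g_0}$ is non-negative and not identically zero, which contradicts \eqref{lambda1}. Dropping the first two terms in $Q_\gamma(w,y)=-m$ gives
\[
m+a\int_{Y_2}|\partial y|^2dx\le C\eps\int_{S_2}y^2d\sigma\le C\eps\Big(1+\int_{Y_2}|\partial y|^2dx\Big).
\]
So the left side is at most $C\eps$. Since $y>0$ and $\int\beta y^2dx=\int\beta\,dx$, the Poincar\'e inequality gives $\|f\|_{H^1(Y_2)}\le C\sqrt\eps$. Interior estimates for \eqref{R0} complete the proof.
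\end{proof}

\subsection{Variational properties of minimal graphs}\

Let $\gamma$ be smooth and admissible. We call a smooth closed $1$-form $\omega$ on $X$ \emph{minimal} if
\begin{equation}\label{MSE}
\Div(\theta\omega)=0,\qquad\text{where }\theta=(1+|\omega|^2)^{-1/2}.
\end{equation}
Equivalently, the graphs of its local primitives are minimal in $(X\times\R,g_0+dt^2)$. Their induced metrics fit together to form the metric $g_\omega=g_0+\omega\otimes\omega$ on $X$.

\begin{lemma}\label{stabLemma}
Let $\omega$ be minimal. Let $\Lambda$ be the first eigenvalue of $-4\Delta_{g_\omega}+R_{g_\omega}$. Write its positive eigenfunction as $\theta^{1/2}v$, normalized so that $\int\beta y^2v^2dx=1$. Then
\begin{equation}\label{gain}
\int_X\Big(4\theta^2|\nabla v|^2+\theta^6|\nabla\omega|^2v^2+|\Lambda|v^2\Big)dV\le m.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ and $\II$ be the upward unit normal and the second fundamental form of a local graph. Then $\theta=\langle\nu,\partial_t\rangle$ is a Jacobi field:
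\[
\Delta_{g_\omega}\theta+\big(|\II|_{g_\omega}^2+\Ric(\nu,\nu)\big)\theta=0.
\]
Combining this with the Gauss equation gives
\[
R_{g_\omega}=R_{g_0}+|\II|_{g_\omega}^2+2\theta^{-1}\Delta_{g_\omega}\theta .
\]
Multiply the eigenvalue equation by $\theta^{1/2}v$ and integrate by parts. Since $\theta\,dV_{g_\omega}=dV$, we obtain
\[
\Lambda\int_Xv^2dV=\int_X\Big(4|dv|_{g_\omega}^2+\big(R_{g_0}+|\II|_{g_\omega}^2+|d\log\theta|_{g_\omega}^2\big)v^2\Big)dV .
\]
We have $\Lambda\le0$ by \eqref{lambda1}, and $\int R_{g_0}v^2dV=-m$ by \eqref{R0}. Finally, $g_\omega\le\theta^{-2}g_0$ and $\II=\pm\theta\nabla\omega$.
\end{proof}

\section{Rigidity of small spherical caps}\label{Sec_rig}

After rescaling, Theorem~\ref{mainThm} takes the following form.

\begin{theorem}\label{rigThm}
Let $\eps>0$ be sufficiently small, depending only on $n$. Suppose that $(M,g)$ is compact and connected, that $\partial M$ is isometric to $(S_1,\hat g)$, and that
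\[
R_g\ge\lambda\ \text{ on }M,\qquad H_g\ge H_{\hat g}\ \text{ on }\partial M.
\]
Then $(M,g)$ is isometric to $(\{r\le1\},\hat g)$.
\end{theorem}

In this section we prove the theorem assuming that a large part of $X_9$ has almost Euclidean coordinates (Assumption~\ref{chart}). Section~\ref{Sec_chart} shows that this assumption always holds.

\subsection{Almost flat charts}\

Let $H_0^1$ be the space of $H^1$ functions on $X_9$ that vanish on $S_9$. Below, $\|\cdot\|$ is the norm of $L^2(X_9,dV)$.

\begin{assumption}\label{chart}
The metric $\gamma$ is smooth and admissible, and $\|f\|^2_{H^1(Y_6)}\le Cm$. Moreover, there exist a smooth map $F:X_9\to\R^n$, a relatively open set $G\subset X_9$, and a Lipschitz function $\chi:X_9\to[0,1]$ with compact support in $G$, such that:
\begin{enumerate}[\rm(1)]
\item $|F|\le C$ everywhere, $F=x$ for $r\ge8$, and $\chi=1$ for $r\ge6$;
\item $\frac12F^*g_E\le g_0\le2F^*g_E$ on $G$;
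\item if we use $z=F$ as local coordinates on $G$ and write $g_0=g_E+h$, then
\[
\int_G\big(|h|^2+|\partial h|^2\big)dV+\|\nabla\chi\|^2+\vol\{0<\chi<1\}\le Cm;
\]
\item $\vol(G)\le C$, and $\int_G\phi^2dV\le C\|\nabla\phi\|^2$ for all $\phi\in H_0^1$.
\end{enumerate}
\end{assumption}

We do not require $F$ to be injective. We will use only that $(G,F^*g_E)$ is a flat manifold with boundary $S_9$, whose volume element we denote by $dz$. Functions on $\R^n$ are regarded as functions on $G$ by composition with $F$. Since $\nabla\chi=0$ almost everywhere outside $\{0<\chi<1\}$, item (3) also gives
\begin{equation}\label{chiL1}
\int_{X_9}|\nabla\chi|\,dV\le Cm .
\end{equation}

\subsection{An upper bound for the mass}\

In this subsection we suppose that Assumption~\ref{chart} holds and that
\[
R_\gamma\ge\lambda-\tau,\qquad 0\le\tau\le\lambda/2 .
\]
Write $\gamma=U^{4/(n-2)}g_0$ on $X_9$, so that $U=U_0/y$ for $r\ge2$. Since $g_0$ is scalar-flat on $X_9$, we have $-\Delta U\ge c'U^p$, where $c'=c-\tau/a$. We transplant the model functions by setting
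\[
\tilde U=1+\chi\,(U_0\circ F-1),\qquad \tilde Z=1+\chi\,(Z_0\circ F-1).
\]
On the image of $F$, the functions $U_0-1$ and $Z_0-1$ and their first two derivatives are $O(\eps)$.

We have no upper bound for $U$ in $M$, but none is needed. By convexity of $t\mapsto t^p$,
\begin{equation}\label{linIneq}
-\Delta U\ge qU-b,\qquad q:=pc'\chi\tilde U^{p-1},\qquad b:=(p-1)c'\chi\tilde U^p .
\end{equation}
Define
\begin{align*}
B(\phi,\psi)&=\int_{X_9}\big(\langle\nabla\phi,\nabla\psi\rangle-q\phi\psi\big)dV,\\
\ell(\phi)&=B(\tilde U,\phi)+\int_{X_9}b\phi\,dV=\int_{X_9}\big(\langle\nabla\tilde U,\nabla\phi\rangle-c'\chi\tilde U^p\phi\big)dV .
\end{align*}
The function $q$ is $O(\eps)$ and is supported in $G$. So Assumption~\ref{chart}(4) gives
\begin{equation}\label{coercive}
B(\phi,\phi)\ge\tfrac12\|\nabla\phi\|^2\qquad\text{for }\phi\in H_0^1 .
\end{equation}

\begin{lemma}\label{residual}
For all $\phi\in H_0^1$ we have $|\ell(\phi)|+|B(\tilde Z,\phi)|\le C(\eps\sqrt m+\tau)\|\nabla\phi\|$.
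\end{lemma}

\begin{proof}
We have $d\tilde U=\chi\,dU_0+O(\eps|\nabla\chi|)$, and $\chi\tilde U^p=\chi U_0^p$ outside $\{0<\chi<1\}$. Replacing $g_0$ by $g_E$ changes each coefficient by $O(\eps|h|)$, and replacing $c'$ by $c$ changes the last one by $O(\tau)$. By Cauchy--Schwarz and items (3) and (4),
\[
\ell(\phi)=\int_G\chi\big(\partial U_0\cdot\partial\phi-cU_0^p\phi\big)dz+O\big((\eps\sqrt m+\tau)\|\nabla\phi\|\big).
\]
By \eqref{modelEq}, the integral equals $-\int_G\phi\,\partial\chi\cdot\partial U_0\,dz$, which is $O(\eps\sqrt m\,\|\nabla\phi\|)$. The same steps, with the second equation in \eqref{modelEq}, give the estimate for $B(\tilde Z,\phi)$.
\end{proof}

The cancellation at first order rests on the next identity, which is a form of the static equation of the sphere. Put
\[
e=\partial U_0\cdot\partial Z_0-cU_0^pZ_0=\Div_E(Z_0\,\partial U_0),\qquad T=\frac e2\,g_E-U_0'Z_0'\,dr^2 .
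\]

\begin{lemma}\label{staticLemma}
Let $W=a^{-1}\big((U_0Z_0)(9)-U_0Z_0\big)$. Then $T=\partial^2W-(\Delta_EW)g_E$.
\end{lemma}

\begin{proof}
Both tensors are rotationally symmetric, so it suffices to compare their traces and their radial components. By \eqref{modelEq},
\[
-(n-1)\Delta_EW=\tfrac{n-2}4\Delta_E(U_0Z_0)=\tfrac{n-2}2U_0'Z_0'-\tfrac n2cU_0^pZ_0=\tr T.
\]
With $s=\eps r^2$, differentiation shows that $T_{rr}=-\frac12(U_0'Z_0'+cU_0^pZ_0)$ and $-(n-1)W'/r$ are both equal to
\[
-\tfrac{n-2}{2}\,\eps\,(1+s)^{-n}\big(n-(n-2)s\big).\qedhere
\]
\end{proof}

In the rest of this subsection, integrals over $S_9$ and the area $|S_9|$ are Euclidean unless stated otherwise. Radial functions multiplying them are evaluated at $r=9$.

\begin{lemma}\label{mainTerm}
We have
\[
\ell(\tilde Z)=U_0'Z_0|S_9|+(U_0Z_0)'\int_{S_9}f+O(\eps m+\tau).
\]
\end{lemma}

\begin{proof}
By Assumption~\ref{chart}(3), (4) and \eqref{chiL1},
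\[
\ell(\tilde Z)=\int_G\chi\big(\langle\nabla U_0,\nabla Z_0\rangle-cU_0^pZ_0\big)dV+O(\eps m+\tau).
\]
Now expand $g_0^{ij}$ and $dV$ to first order in $h$. The remainder is $O(\eps|h|^2)$, so
\begin{equation}\label{expansion}
\ell(\tilde Z)=\int_G\chi e\,dz+\int_G\chi\,T_{ij}h_{ij}\,dz+O(\eps m+\tau).
\end{equation}
By the divergence theorem and \eqref{chiL1}, the first integral is $U_0'Z_0|S_9|+O(\eps m)$.

For the second integral, put $J_i=\partial_jh_{ij}-\partial_i\tr h$, and note that $|W|+|\partial W|=O(\eps)$ on $G$. Lemma~\ref{staticLemma} and one integration by parts give
\[
\int_G\chi\,T_{ij}h_{ij}\,dz=W'\int_{S_9}(h_{rr}-\tr h)-\int_G\chi\,\partial W\cdot J\,dz+O(\eps m).
\]
On $S_9$ we have $h=\frac4{n-2}fg_E+O(f^2)$, and $\int_{S_9}f^2\le Cm$ by the trace inequality. The boundary term is therefore
\[
-aW'\int_{S_9}f+O(\eps m)=(U_0Z_0)'\int_{S_9}f+O(\eps m).
\]

It remains to show that the term containing $J$ is $O(\eps m)$. Let
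\[
\mathcal J^i=\sqrt{\det g_0}\,\big(g_0^{jk}\Gamma^i_{jk}-g_0^{ij}\Gamma^k_{jk}\big)=J_i+O(|h||\partial h|).
\]
The coordinate formula for scalar curvature reads $R_{g_0}\sqrt{\det g_0}=\partial_i\mathcal J^i+O(|\partial h|^2)$. Since $R_{g_0}=0$ on $G$, we get $\partial_i\mathcal J^i=O(|\partial h|^2)$. As $W=0$ on $S_9$,
\[
\int_G\chi\,\partial W\cdot J\,dz=-\int_GW\big(\chi\,\partial_i\mathcal J^i+\partial\chi\cdot\mathcal J\big)dz+O(\eps m)=O(\eps m).\qedhere
\]
\end{proof}

\begin{prop}\label{massProp}
If Assumption~\ref{chart} holds and $R_\gamma\ge\lambda-\tau$ with $0\le\tau\le\lambda/2$, then $m\le C\tau$.
\end{prop}

\begin{proof}
By \eqref{coercive} and Lemma~\ref{residual}, there is a function $Z=\tilde Z+\psi$ with $\psi\in H_0^1$ such that
\begin{equation}\label{Zsol}
B(Z,\phi)=0\ \text{ for all }\phi\in H_0^1,\qquad \|\nabla\psi\|\le C(\eps\sqrt m+\tau).
\end{equation}
The boundary value $Z_0(9)$ is positive. Taking $\phi=\min(Z,0)$ therefore shows that $Z\ge0$. Multiplying \eqref{linIneq} by $Z$ and integrating, we find
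\begin{equation}\label{flux}
\int_{S_9}Z\,\partial_\nu U\,d\sigma_{g_0}\le B(U,Z)+\int_{X_9}bZ\,dV .
\end{equation}
Since $U=U_0/y$ near $S_9$, the left side is exactly
\begin{equation}\label{fluxLHS}
Z_0\int_{S_9}y^2\partial_r(U_0/y)=U_0'Z_0\Big(|S_9|+\int_{S_9}f\Big)-U_0Z_0\int_{S_9}\partial_ry .
\end{equation}

To evaluate the right side, fix a smooth cutoff $\xi$ that vanishes on $X_8$ and equals $1$ near $S_9$. Put $\eta=\xi U_0(y^{-1}-1)$. Then $\|\eta\|_{H^1}\le C\sqrt m$ and $U-\tilde U-\eta\in H_0^1$. By \eqref{Zsol}, the right side of \eqref{flux} equals
\[
\ell(Z)+B(\eta,Z)=\ell(\tilde Z)+B(\eta,\tilde Z)+\ell(\psi)+B(\eta,\psi).
\]
The last two terms are $O(\eps m+\tau)$, by Lemma~\ref{residual}, Assumption~\ref{chart}(4) and \eqref{Zsol}. On the support of $\eta$ we have $\tilde U=U_0$, $\tilde Z=Z_0$ and $h=O(|f|)$. So \eqref{modelEq} gives
\[
B(\eta,\tilde Z)=Z_0'\int_{S_9}\eta+O(\eps m+\tau)=-U_0Z_0'\int_{S_9}f+O(\eps m+\tau).
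\]
Together with Lemma~\ref{mainTerm}, this shows that the right side of \eqref{flux} is
\[
U_0'Z_0\Big(|S_9|+\int_{S_9}f\Big)+O(\eps m+\tau).
\]
The main term here cancels against the first term on the right of \eqref{fluxLHS}, and we are left with
\[
-U_0Z_0\int_{S_9}\partial_ry\le C(\eps m+\tau).
\]
On the other hand, \eqref{R0} and Lemma~\ref{aprioriLemma} give
\[
-\int_{S_9}\partial_ry=\int_{Y_9}\Delta_Ey\,dx=\frac ma\int\beta y\,dx\ge\frac m{2a}.
\]
Thus $m\le C(\eps m+\tau)$, and the first term on the right can be absorbed when $\eps$ is small.
\end{proof}

\subsection{Smoothing and rigidity}\

\begin{lemma}\label{smoothLemma}
Let $\gamma$ be admissible with a corner along $S_1$, and suppose that $R_\gamma\ge\lambda-\tau$ with $0\le\tau<\lambda/2$. Then there are smooth admissible metrics $\gamma_j$ such that $R_{\gamma_j}\ge\lambda-\tau-o(1)$ and $m(\gamma_j)\to m(\gamma)$. The corresponding functions $y_j$ converge to $y$ weakly in $H^1(Y_2)$.
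\end{lemma}

\begin{proof}
Miao's mollification \cite[Section 3]{Miao02} gives smooth metrics $\bar\gamma_j$ that converge uniformly to $\gamma$ and agree with it outside the $1/j$-neighborhood of $S_1$. In that neighborhood,
\[
R_{\bar\gamma_j}=2(H_--H_+)\varrho_j+O_\gamma(1),
\]
where $\varrho_j\ge0$ is an approximate identity in the normal variable and $O_\gamma(1)$ is bounded independently of $j$. By the Sobolev and trace inequalities,
\[
|Q_{\bar\gamma_j}(w,y)-Q_\gamma(w,y)|\le o(1)\|w\|_{H^1}^2
\]
uniformly in $(w,y)$. Hence the masses converge, and the minimizers converge weakly.

It remains to correct the scalar curvature within the conformal class. Choose smooth, uniformly bounded functions $e_j\ge(\lambda-\tau-R_{\bar\gamma_j})_+$, supported in the $2/j$-neighborhood of $S_1$. Solve $-a\Delta_{\bar\gamma_j}\psi_j=e_j$ on $X_2$ with $\psi_j=0$ on $S_2$. Then $\psi_j\ge0$. Since $e_j\to0$ in $L^n$, we have $\psi_j\to0$ uniformly, and smoothly on $\{3/2\le r\le2\}$. Cut $\psi_j$ off inside this annulus and set $\gamma_j=(1+\psi_j)^{4/(n-2)}\bar\gamma_j$. The conformal change formula gives the stated lower bound.
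\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigThm}]
We use the fact, proved in Proposition~\ref{chartProp} below, that every smooth admissible metric satisfies Assumption~\ref{chart}.

Extend $g$ by $\hat g$ to an admissible metric $\gamma$, and apply Lemma~\ref{smoothLemma} with $\tau=0$. Lemma~\ref{aprioriLemma} and Proposition~\ref{massProp} give $m(\gamma_j)\to0$, so $m(\gamma)=0$. Since $\|y_j-1\|_{H^1(Y_6)}^2\le Cm(\gamma_j)$, we also have $y=1$ on $Y_6$. The function $y$, extended by $U_0w$, is harmonic in the interior of $Y_1$, and so it equals $1$ on all of $Y_1$. Therefore $g_0$ is smooth and scalar-flat on $M$, and $\partial M$ is the unit sphere. By the Euler--Lagrange equation along the corner, $\partial M$ has mean curvature $n-1$.

We claim that $g_0$ is Ricci-flat on $M$. Let $k$ be a symmetric tensor with compact support in the interior of $M$, and consider $\gamma_t=\gamma+tw^{-4/(n-2)}k$. For small $|t|$, Lemmas~\ref{smoothLemma} and \ref{aprioriLemma} give $m(\gamma_t)\ge0=m(\gamma)$. Since $-m$ is a simple eigenvalue, it is differentiable in $t$, and
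\[
0=-\frac d{dt}\Big|_{t=0}m(\gamma_t)=\frac d{dt}\Big|_{t=0}\int_MR_{g_0+tk}\,dV_{g_0+tk}=-\int_M\langle\Ric_{g_0},k\rangle\,dV .
\]
This proves the claim.

Let $u:M\to\R^n$ be the $g_0$-harmonic map with boundary values $x$. Reilly's formula \cite{Rei77}, summed over the components of $u$, gives
\[
\int_M|\nabla^2u|^2dV+(n-1)\int_{\partial M}|\partial_\nu u-x|^2d\sigma=0 .
\]
Thus $du$ is parallel, and it is an isometry along $\partial M$. So $u$ is a local isometry. By the maximum principle it maps the interior of $M$ into the open unit ball, and it is a diffeomorphism on the boundary. It follows that $u$ is an isometry from $(M,g_0)$ onto the unit ball.

We can now write $g=U^{4/(n-2)}g_E$ on $\{r\le1\}$. The hypotheses become $-\Delta_EU\ge cU^p$ in the ball, with $U=U_0$ and $\partial_rU\ge U_0'$ on $S_1$. By \eqref{modelEq} and Green's formula,
\[
c\int_{r\le1}Z_0\big(U^p-U_0^p-pU_0^{p-1}(U-U_0)\big)dx\le-\int_{S_1}Z_0\,\partial_r(U-U_0)\,d\sigma\le0 .
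\]
Since $Z_0>0$ and $t\mapsto t^p$ is strictly convex, $U=U_0$.
\end{proof}

\section{Existence of an almost flat chart}\label{Sec_chart}

Throughout this section $\gamma$ is a smooth admissible metric. We construct $n$ minimal graphs, estimate them in the part of $X$ where the geometry is known, and then cut off the region where their height functions are not good coordinates.

\subsection{Existence of minimal graphs}\

Fix a smooth map $\pi:X\to\T$ that sends $X_3$ to the origin, is the identity on $Y_4$, and is a fixed radial map in between. The closed forms $\alpha_i=\pi^*dx^i$ are supported in $Y_3$ and satisfy $|\alpha_i|\le C$. On $X_9$ they have the bounded primitives $\pi^i=x^i\circ\pi$.

We use the interior gradient estimate for minimal graphs in a Riemannian product \cite{Spr07}. It bounds the gradient of a solution at the center of a small geodesic ball in terms of its oscillation on the ball, the radius, and the geometry of the ball.

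\begin{lemma}\label{existLemma}
For each $i$ there is a smooth function $\varphi_i$ on $X$, with mean zero on $(Y_6,g_E)$, such that $\omega_i=\alpha_i+d\varphi_i$ is minimal. Moreover, $|\varphi_i|\le C$ on $X$, and $\|\varphi_i\|_{C^k(Y_5)}\le C_k$ for each $k$.
\end{lemma}

\begin{proof}
We apply the continuity method to $\omega=t\alpha_i+d\varphi$ for $t\in[0,1]$, starting from $\varphi=0$. The linearization of \eqref{MSE} is an elliptic operator in divergence form, which is invertible modulo constants. So the set of $t$ for which a solution exists is open.

For the a priori estimates, note that by convexity a solution minimizes $\int_X(\theta^{-1}-1)\,dV$ in its cohomology class. Comparison with $t\alpha_i$ shows that this integral is at most $C$. Hence $(Y_3,g_\omega)$ has volume at most $C$.

Let $x_0\in Y_4$, and consider the graph of a local primitive of $\omega$ near $x_0$. By Lemma~\ref{aprioriLemma} and the monotonicity formula, the part of the graph within distance $1/4$ of the point above $x_0$ has area at least $1/C$. On this part, $|\varphi-\varphi(x_0)|\le C$. Since $Y_4$ is connected, $\varphi(Y_4)$ is an interval, and the volume bound shows that its length is at most $C$. On $X_4$, the function $t\pi^i+\varphi$ solves the minimal surface equation. The maximum principle then bounds the oscillation of $\varphi$ on all of $X$ by $C$.

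The interior gradient estimate and elliptic regularity now bound all derivatives of $\varphi$ on $X$, with constants depending on $g_0$. So the set of $t$ is also closed. On $Y_5$ the constants depend only on $n$ and $k$, by Lemma~\ref{aprioriLemma}.
\end{proof}

Let $\theta_i$, $v_i$ and $\Lambda_i$ be associated with $\omega_i$ as in Lemma~\ref{stabLemma}.

\subsection{Estimates away from $M$}\

In this subsection Sobolev norms are Euclidean. We will use the inequality
\begin{equation}\label{necas}
\|\partial\psi\|_{L^2(Y_6)}\le C\|\partial^2\psi\|_{H^{-1}(Y_6)}\qquad\text{for }\psi\in C^\infty(Y_6).
\end{equation}
Indeed, Ne\v cas' inequality \cite{Nec66} states that on a connected Lipschitz domain, the $L^2$-distance of a function from the constants is controlled by the $H^{-1}$-norm of its gradient. So $\|d\psi-\kappa\|_{L^2}\le C\|\partial^2\psi\|_{H^{-1}}$ for some constant covector $\kappa$. Integrating $d\psi-\kappa$ over a tube of closed coordinate circles in $Y_6$, in each coordinate direction, shows that $|\kappa|\le C\|d\psi-\kappa\|_{L^2}$. This proves \eqref{necas}.

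\begin{lemma}\label{extLemma}
We have
\[
\|f\|_{H^1(Y_6)}+\|v_i-1\|_{H^1(Y_6)}+\|\varphi_i\|_{H^2(Y_6)}\le C\sqrt m .
\]
Moreover, $\|v_i-1\|_{C^0(Y_6)}+\|\varphi_i\|_{C^2(Y_6)}$ is bounded by a quantity that depends only on $n$ and $\eps$ and tends to zero with $\eps$.
\end{lemma}

\begin{proof}
On $Y_5$ we have $\theta_i\ge1/C$. So \eqref{gain} and the normalization $\int\beta y^2v_i^2dx=\int\beta y^2dx=1$ give
\[
\|v_i-1\|_{H^1(Y_5)}\le C\sqrt m,\qquad|\Lambda_i|\le Cm.
\]
The eigenvalue equation then bounds $v_i$ in $C^2(Y_6)$. Since $m\le C\eps$, interpolation shows that $v_i$ is uniformly close to $1$ on $Y_6$. Using \eqref{gain} once more, we get
\begin{equation}\label{hessExt}
\|\nabla\omega_i\|_{L^2(Y_6)}\le C\sqrt m .
\end{equation}

On $Y_6$ we have $\omega_i=dx^i+d\varphi_i$, and hence $\partial^2\varphi_i=\nabla\omega_i+O(|\partial f|)$. By \eqref{necas} and the Poincar\'e inequality,
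\begin{equation}\label{phiEst}
\|\varphi_i\|_{H^2(Y_6)}\le C\big(\sqrt m+\|\partial f\|_{L^2(Y_6)}\big).
\end{equation}
The right side is $O(\sqrt\eps)$, so $\varphi_i$ is small in $C^2(Y_6)$ by interpolation. In particular, the forms $\omega_i$ are a coframe on $Y_6$, and the dual frame is bounded in $C^1$.

The Ricci identity expresses the curvature tensor of $g_0$, applied to $\omega_i$, through first derivatives of $\nabla\omega_i$. By \eqref{hessExt}, the curvature tensor therefore has norm at most $C\sqrt m$ in $H^{-1}(Y_6)$. Write $g_0=e^{2\sigma}g_E$. Its Schouten tensor is
\[
-\partial^2\sigma+d\sigma\otimes d\sigma-\tfrac12|\partial\sigma|^2g_E ,
\]
and $|\partial\sigma|\le C\sqrt\eps$. So \eqref{necas} yields
\[
\|\partial\sigma\|_{L^2(Y_6)}\le C\sqrt m+C\sqrt\eps\,\|\partial\sigma\|_{L^2(Y_6)}.
\]
For small $\eps$ this gives $\|\partial f\|_{L^2(Y_6)}\le C\sqrt m$. The normalization of $y$ and \eqref{phiEst} complete the proof.
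\end{proof}

\subsection{Cutting off the degenerate region}\

\begin{prop}\label{chartProp}
Every smooth admissible metric satisfies Assumption~\ref{chart}.
\end{prop}

\begin{proof}
The estimate for $f$ is part of Lemma~\ref{extLemma}. Fix a smooth cutoff $\zeta$ that equals $1$ on $X_7$ and vanishes for $r\ge8$. On $X_9$ define
\[
F^i=\pi^i+\zeta\varphi_i,\qquad k^{ij}=\langle dF^i,dF^j\rangle-\delta^{ij},\qquad
\rho=\min\Big\{1,\ 2|k|+2\sum_i(1-v_i)_+\Big\},
\]
where $|k|$ is the Hilbert--Schmidt norm. Let $G=\{\rho<1\}$. Let $\chi$ equal $1$ where $\rho\le\frac14$, equal $0$ where $\rho\ge\frac12$, and equal $2-4\rho$ in between.

Lemmas~\ref{aprioriLemma} and \ref{extLemma} show that on the annulus $A=\{6\le r\le9\}$,
\begin{equation}\label{annulus}
\rho<\tfrac14,\qquad\int_A\big(|\nabla^2F|^2+|\nabla\rho|^2+\rho^2\big)dV\le Cm .
\end{equation}
Together with Lemma~\ref{existLemma}, this gives item (1). Item (2) holds because $|k|<\frac12$ on $G$.

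On $G\cap X_7$ we have $dF^i=\omega_i$, $\theta_i\ge\frac12$ and $v_i>\frac12$. There $|\nabla\rho|\le C\big(|\nabla^2F|+\sum_i|\nabla v_i|\big)$, while $\nabla\rho=0$ almost everywhere outside $G$. So \eqref{gain} and \eqref{annulus} imply
\begin{equation}\label{hessGood}
\int_G|\nabla^2F|^2dV+\|\nabla\rho\|^2\le Cm .
\end{equation}

Next we prove item (4). The function $u=\pi^1+\varphi_1$ satisfies $|u|\le C$ and $du=\omega_1$ on $X_9$. For $\phi\in H_0^1$, test \eqref{MSE} with $u\phi^2$. This gives
\[
\int_{X_9}\theta_1|\omega_1|^2\phi^2dV=-2\int_{X_9}u\phi\,\theta_1\langle\omega_1,d\phi\rangle\,dV
\le C\Big(\int_{X_9}\theta_1|\omega_1|^2\phi^2dV\Big)^{1/2}\|\nabla\phi\| .
\]
Since $\theta_1|\omega_1|^2\ge\frac14$ on $G$, we conclude that $\int_G\phi^2dV\le C\|\nabla\phi\|^2$.

Now fix a cutoff $\phi_0$ that equals $1$ on $X_8$ and vanishes on $S_9$. Taking $\phi=\phi_0$ gives $\vol(G)\le C$. Taking $\phi=\phi_0\rho$, and using \eqref{annulus} and \eqref{hessGood}, gives
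\begin{equation}\label{rhoL2}
\int_G\rho^2dV\le Cm .
\end{equation}

It remains to check item (3). In the coordinates $z=F$ we have $g_0^{ij}=\delta^{ij}+k^{ij}$, and the Christoffel symbols are the components of $-\nabla^2F$. Hence $|h|\le C\rho$ and $|\partial h|\le C|\nabla^2F|$ on $G$. Also $|\nabla\chi|\le4|\nabla\rho|$, and $\{0<\chi<1\}$ is a subset of $G$ on which $\rho>\frac14$. So item (3) follows from \eqref{hessGood} and \eqref{rhoL2}.
\end{proof}

This completes the proof of Theorem~\ref{rigThm}, and hence of Theorem~\ref{mainThm}.

\section{Variants}\label{Sec_var}

We conclude with two consequences of Theorem~\ref{mainThm}. The first says that the scalar curvature of the sphere cannot be raised by any change of metric or topology that is confined to a small cap.

\begin{theorem}\label{closedThm}
Let $(N^n,g)$ be closed and connected, with $n\ge3$ and $R_g\ge n(n-1)$. Suppose that $N$ contains a domain isometric to the closure of $\S^n\setminus\B_\delta$, where $\delta\le\delta_n$. Then $(N,g)$ is isometric to $\S^n$.
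\end{theorem}

\begin{proof}
The closure of the complement of that domain is connected, because $N$ and $\partial\B_\delta$ are connected. It satisfies the hypotheses of Theorem~\ref{mainThm}, so it is isometric to $\B_\delta$. Every isometry of $\partial\B_\delta$ extends to $\B_\delta$, and the conclusion follows.
\end{proof}

The second is a sharp bound for fill-ins of the unit sphere with a small positive lower bound on scalar curvature. It is the counterpart for $\kappa>0$ of the rigidity of the Euclidean ball in \cite{Miao02,ST02}.

\begin{cor}
Let $0<\kappa\le\sin^2\delta_n$. Let $(M^n,g)$ be compact and connected, with $R_g\ge n(n-1)\kappa$ and with $\partial M$ isometric to the unit sphere. Then
\[
\min_{\partial M}H_g\le(n-1)\sqrt{1-\kappa}.
\]
Equality holds only if $M$ is a geodesic ball in the sphere of curvature $\kappa$.
\end{cor}

\begin{proof}
If $H_g\ge(n-1)\sqrt{1-\kappa}$ everywhere, apply Theorem~\ref{mainThm} to $\kappa g$ with $\sin\delta=\sqrt\kappa$.
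\end{proof}

\begin{remark}
Our proof does not give a useful numerical value for $\delta_n$. Let $\delta_n^*$ be the supremum of all constants for which Theorem~\ref{mainThm} holds. Theorem~\ref{mainThm} and \cite{BMN11} show that $0<\delta_n^*<\pi/2$. We do not know its value in any dimension $n\ge3$, or whether it stays bounded away from zero as $n\to\infty$.
\end{remark}

\end{document}
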